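\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Nat}{\operatorname{Nat}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\HH}{\mathbb H}
\newcommand{\R}{\mathbb R}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cA}{\mathcal A}

\title{Anick Fibrations for Mod $2$ Moore Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
For every power $n\geq2$ of $2$ we construct a $2$-local fibration $S^{2n-1}\to T\to\Omega S^{2n+1}$ whose total space begins with the mod $2$ Moore space.
\end{abstract}
\maketitle

\section{Introduction}

This paper constructs an infinite family of Anick fibrations for mod $2$ Moore spaces. Write $P^m(2)=\Sigma^{m-2}\R P^2$, and write $J_k(X)$ for the $k$-th stage of the James construction $J(X)$. An {\em Anick fibration of degree $q$} is a $p$-local fibration $S^{2n-1}\to T\to\Omega S^{2n+1}$ whose connecting map has degree $q$ on the bottom cell. We prove two results.

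\begin{theorem}
Let $n=2^b$ with $b\geq1$. Localized at $2$, there is a homotopy fibration sequence
$$
\Omega^2S^{2n+1}\stackrel{\partial}{\longrightarrow}S^{2n-1}\longrightarrow T\longrightarrow\Omega S^{2n+1}
$$
in which $\partial$ has degree $2$ on the bottom cell. In particular, the $(4n-2)$-skeleton of $T$ is $P^{2n}(2)$.
\end{theorem}

\begin{theorem}
Let $n\geq2$ be any even integer and let $K=2^{n+1}-3$. Localized at $2$, there is a fibration with fibre $S^{2n-1}$ over $J_K(S^{2n})$ whose connecting map has degree $2$ on the bottom cell.
\end{theorem}

The case $n=2$ is the classical fibration $S^3\to\Omega(S^3\langle3\rangle)\to\Omega S^5$. Together with a theorem of Cohen [C], it is what splits $\Omega^2(S^3\langle3\rangle)$ off $\Omega_0^3\Sigma\R P^2$ in Wu's paper [Wu]. Fibrations of degree $p^r$ were conjectured in connection with the exponent theorem of Cohen, Moore and Neisendorfer [CMN]. They were constructed by Anick [A] for $p\geq5$, by Gray and Theriault [GT] for $p\geq3$, and by Theriault [T] for $p=2$ and $r\geq3$. For even $n$, maps $\Omega^2S^{2n+1}\to S^{2n-1}$ of degree $2$ are known, see [R], and the corresponding desuspension gives Selick's exponent bound [S]. The only earlier fibrations of degree $2$ that we know of have $n\leq8$ and come from elements of Hopf invariant one.

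As in [GT], we obtain $T$ by extending classifying maps from a fibre to a total space. Our classifying maps are the $k$-invariants of the Goodwillie tower of the sphere. We extend them naturally in a vector space, so that Weiss's calculus [W] and the results of Arone and Mahowald [AM] control the obstructions. Weiss's calculus was applied to the suspension maps of spheres by Arone [Ar], and Nervo [N] has asked for an approach to [CMN] through calculus. The obstructions are removed by doubling the vector space and, in high degrees, by a free action of $Sp(1)$.

We fall short in two respects. We do not know whether the fibration of Theorem 1.2 extends over all of $\Omega S^{2n+1}$ for every even $n$. We also do not settle the question behind this subject, whether $P^m(2)$ has a homotopy exponent. The recent counterexamples to Moore's conjecture [HLWY, IKMS] use Moore spaces of large order and leave that question open.

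\section{Proofs of Theorems 1.1 and 1.2}

Functors and natural maps are homotopy coherent, and limits and colimits are homotopy limits and colimits. Spectra are localized at $2$, and $\Nat(A,B)$ is the spectrum of natural maps between two functors to spectra. We write $H$ for the mod $2$ Eilenberg--Mac Lane spectrum and $\cA$ for the Steenrod algebra. Throughout, $l=2^j$.

Let $\cJ$ be the topological category of finite dimensional quaternionic inner product spaces and linear isometries. For a vector space $V$, let $|V|$ be its real dimension, $S(V)$ its unit sphere and $kV=\R^k\otimes V$. There is a cofibre sequence
$$
S(V)_+\longrightarrow S^0\stackrel{\alpha}{\longrightarrow}S^V.
$$
The letter $c$ denotes constants independent of the vector spaces. Let $\partial_d$ be the $d$-th Goodwillie derivative of the identity functor [G], and put
$$
D_j(V)=\bigl(\partial_l\wedge(\Sigma^{-1}S^V)^{\wedge l}\bigr)_{h\Sigma_l}.
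$$

We use the following facts about a sphere $S^m$ of positive odd dimension. By [AM], the spectrum $(\partial_d\wedge(S^m)^{\wedge d})_{h\Sigma_d}$ is contractible unless $d$ is a power of $2$. For $d=l>1$ its homotopy groups are finite, its cohomology is free over the subalgebra of $\cA$ generated by the $Sq^i$ with $i<l$, and its Poincar\'e series is
$$
z^{\,l(m+1)-2j-1}\prod_{i=1}^j(1-z^{2^i-1})^{-1}.
$$
Let $E=(\mathbb Z/2)^j$, with real regular representation $\rho$. By [AD], this spectrum is the Steinberg summand of $\Sigma^{-j}(S^{m\rho})_{hE}$ for the action of $GL_j(\mathbb F_2)$, naturally in the sphere. By the Thom isomorphism these statements hold for $m=-1$ as well.

\begin{lemma}
There is a tower $S(V)\to\cdots\to F_1(V)\to F_0(V)$ of functors from $\cJ$ to unbased spaces with the following properties.
\begin{enumerate}
\item $F_0(V)$ is the space of paths from $\alpha$ to $0$ in $\Omega^\infty S^V$. For $j\geq1$, $F_j$ is the fibre of a natural map $\kappa_j:F_{j-1}\to\Omega^\infty\Sigma D_j$.
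\item For $V\neq0$ the tower converges to $S(V)_{(2)}$, and $S(V)_{(2)}\to F_{j-1}(V)$ is $(l|V|-c)$-connected.
\end{enumerate}
\end{lemma}

\noindent{\em Proof:} First work integrally and with real $V$. Let $T_dS$ be the Weiss approximations of $V\mapsto S(V)$. Since $S(V\oplus\R)=S^V$, the spaces $T_dS(V\oplus\R)$ form the Goodwillie tower of $S^V$. By Freudenthal's theorem, $T_1S$ is the path space in (1).

For $d\geq2$ let $C$ be the suspension spectrum of the cofibre of $T_dS\to T_{d-1}S$. The fibre of this map is $(d|V|-c)$-connected and its target is $(|V|-2)$-connected. By the Blakers--Massey theorem, the map from $T_dS$ to the fibre of $T_{d-1}S\to\Omega^\infty C$ is $((d+1)|V|-c)$-connected. Applying $T_d$ shows that $T_dS$ is the fibre of $T_{d-1}S\to\Omega^\infty T_dC$.

The functor $T_dC$ is homogeneous, and the same estimate gives
$$
T_dC(V\oplus\R)\simeq\Sigma(\partial_d\wedge(S^V)^{\wedge d})_{h\Sigma_d}.
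$$
In Weiss's classification of homogeneous functors by $O(d)$-spectra, the shift by $\R$ is the smash product with $S^{\R^d}$, which is invertible. Hence $T_dC(V)\simeq\Sigma(\partial_d\wedge(\Sigma^{-1}S^V)^{\wedge d})_{h\Sigma_d}$.

Now restrict to $\cJ$. The spaces $T_dS(V)$ with $d\geq1$ are empty for $V=0$ and simply connected otherwise, so we may localize them at $2$. The layers with $d$ not a power of $2$ disappear. Put $F_j=(T_lS)_{(2)}$.\qed

\medskip
Call a spectrum $Y$ {\em free} if it is bounded below, has finite homotopy groups, and there is a map from a free $\cA$-module to $H^*Y$ which is bijective in negative degrees. The generators then give a map from $Y$ to a product of suspensions of $H$ which is an isomorphism on $\pi_i$ for $i\leq-2$. So $\pi_{-2}Y$ is dual to the space of generators of degree $-2$, and the Hurewicz map $\pi_{-2}Y\to H_{-2}Y$ is injective. The condition on $H^*Y$ is preserved by extensions of $\cA$-modules.

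\begin{lemma}
Let $j\geq1$ and $V\in\cJ$. The bottom cell of $D_j(V)$ has dimension $l|V|-2j-1$. Let $Y$ be a suspension or desuspension of $D_j(V)$ with bottom cell in dimension $s\geq-\max(l,2j+1)$. Then $Y$ is free on one generator of degree $s$, and so $\pi_{-2}Y=0$ unless $s=-2$. In particular, $\pi_{-2}D_j(0)=0$.
\end{lemma}

\noindent{\em Proof:} Consider the map $\cA\to H^*D_j(V)$ given by the bottom class. The two sides have the same dimension in relative degrees at most $l$, and the map is injective in relative degrees less than $l$. This suffices for $j\geq3$. For $j=1,2$ we must check injectivity in relative degree $l$.

Recall that $4$ divides $|V|$. For $j=1$ the bottom class is $x^{|V|-1}$, on which $Sq^2$ is nonzero. For $j=2$ it is $\Delta^{|V|}x^{-1}y^{-1}$, where $x,y$ is a basis of $H^1BE$ and $\Delta=xy(x+y)$. We have $Sq^i\Delta^{|V|}=0$ for $0<i<8$, and the elements
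$$
Sq^4(x^{-1}y^{-1})=\sum_{i=0}^4x^{i-1}y^{3-i},\qquad Sq^3Sq^1(x^{-1}y^{-1})=x^2+y^2
$$
are independent.\qed

\medskip
Let $L(k,d)$ be the space of isometries $\HH^k\to\HH^d$. Its cohomology is the exterior algebra on classes $x_i$ of degree $4i-1$ for $d-k<i\leq d$. This is a subalgebra of $H^*Sp(d)$, in which the $x_i$ are primitive. By {\em doubling} we mean restriction of functors along $U\mapsto2U$. A superscript $\infty$ denotes the colimit under repeated doubling.

\begin{lemma}
Let a finite group $\Gamma$ act on a spectrum $\Theta$ and orthogonally on $\R^d$, and let $D(U)=(\Theta\wedge S^{dU})_{h\Gamma}$ for $U\in\cJ$.
\begin{enumerate}
\item If $A(U)$ is $((d+1)|U|-c)$-connected for all large $U$, then $\Nat(A,D)\simeq0$.
\item $\Nat(S^{kU},-)$ preserves colimits, and
$$\Nat(S^{kU},D)\simeq(\Theta\wedge L(k,d)_+)_{h\Gamma}.$$
\item Suppose that $\Theta$ is bounded below, $D(0)$ has finite homotopy groups and $k\leq d$. Then evaluation at $U=0$ gives an equivalence $\Nat(S^{kU},D)^\infty\simeq D(0)$.
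\end{enumerate}
\end{lemma}

\noindent{\em Proof:} (1) Apply Weiss's $T_{4d}$ to $W\mapsto A(U\oplus\HH\otimes W)$, for real $W$, and evaluate at $W=0$. This defines an operation $T$ on functors of $U$, with a natural map $A\to TA$. By the connectivity estimate in the erratum to [W], $TA\simeq0$. Since $D(U\oplus\HH\otimes W)$ is homogeneous of degree $4d$ in $W$, we have $D\simeq TD$. So every map from a suspension or desuspension of $A$ to $D$ is null.

(2) This is the calculation of [W, Section 5], done over $\HH$. Let $\cJ_k(W,U)$ be the Thom space of the bundle $k\cdot f(W)^\perp$ over the space of isometries $f:W\to U$. Then $\cJ_0(W,-)$ is representable, $\cJ_k(0,U)=S^{kU}$, and there are cofibre sequences
$$
\cJ_k(W\oplus\HH,-)\wedge S^{k\HH}\longrightarrow\cJ_k(W,-)\longrightarrow\cJ_{k+1}(W,-).
$$
This gives the statement on colimits, and reduces the formula to the case $D=S^{dU}$. The evident map
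$$
\Sigma^\infty L(k,d)_+\wedge S^{dW}\longrightarrow\Nat(\cJ_k(W,-),S^{dU})
$$
is an equivalence for $k=0$ by Yoneda's lemma. It is an equivalence for all $k$ by induction, comparing the cofibre sequence above with the Gysin sequence of the sphere bundle $L(k+1,d)\to L(k,d)$.

(3) Doubling induces the diagonal map $L(k,d)\to L(2k,2d)$. On $Sp(d)$ the diagonal pulls $x_i$ back to $2x_i=0$. So the colimit of the Stiefel manifolds is mod $2$ acyclic, and evaluation is a mod $2$ homology equivalence. The group $\Gamma$ acts on these manifolds through connected groups, so both sides are rationally trivial.\qed

\medskip
We now set up the construction. Consider pairs of functors
$$
V=W_0\oplus aU\ \subseteq\ V'=W_0\oplus a'U,\qquad1\leq a\leq a',
$$
where $U\in\cJ$ and $W_0\in\cJ$ may depend on an auxiliary variable. Let $\sigma:J(S^V)\to\Omega^\infty S^{V'}$ be the canonical map and put
$$
e=\alpha-2\sigma:J(S^V)\longrightarrow\Omega^\infty S^{V'}.
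$$
Let $X_0$ be the fibre of $e$ over $0$. The fibre of $X_0\to J(S^V)$ over the base point is $F_0(V')$. A {\em tower of height $j$} consists of functors $X_j\to\cdots\to X_0$, where $X_i$ is the fibre of a natural map $X_{i-1}\to\Omega^\infty\Sigma D_i(V')$ extending $\kappa_i$. The fibre of $X_i\to J(S^V)$ over the base point is then $F_i(V')$.

A tower can be restricted along $U\mapsto mU$, and it can be pulled back to a smaller value of $a$. Neither operation changes its value at $U=0$.

\begin{lemma}
There is a filtered spectrum $0=M_0\to M_1\to\cdots\to M$, natural in the pair $V\subseteq V'$, with the following properties.
\begin{enumerate}
\item $B_k=M_k/M_{k-1}$ is naturally equivalent to $S^{kV}\wedge S(V')_+$.
\item The filtration of $H\wedge M$ splits naturally.
\item A tower of height $j-1$ determines a class in $\pi_{-2}\Nat(M,D_j(V'))$, compatible with restriction and pullback. If the class vanishes, the tower extends to height $j$.
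\end{enumerate}
\end{lemma}

\noindent{\em Proof:} The fibres of the maps $e(x):S^0\to S^{V'}$ form a family of spectra over $J(S^V)$. Let $M$ be the colimit of this family relative to the base point, filtered by the James filtration.

The space $J_k(S^V)$ is obtained from $J_{k-1}(S^V)$ by attaching a disc in $kV$. At the centre of this disc $e=(1-2k)\alpha$. Since $1-2k$ is a unit, (1) follows.

After smashing with $H$, the map $2\sigma$ is naturally null. Hence $H\wedge M\simeq H\wedge J(S^V)\wedge S(V')_+$, and (2) follows from the James splitting.

The obstruction to extending $\kappa_j$ over $X_{j-1}$ lies in
$$
\pi_{-2}\Nat\bigl(\Sigma^\infty(X_{j-1}/F_{j-1}(V')),D_j(V')\bigr).
$$
A point of $X_{j-1}$ over $x$ gives a nullhomotopy of $e(x)$. So the fibrewise suspension spectrum of $X_{j-1}$, with disjoint base points, maps to our family. For $U\neq0$ the base is connected, and by Lemma 2.1 this map is $(l|V'|-c)$-connected on fibres. Since $J(S^V)$ is $(|V|-1)$-connected, the induced map $\Sigma^\infty(X_{j-1}/F_{j-1}(V'))\to M$ is $(l|V'|+|V|-c)$-connected. The functor $D_j(V')$ has the form in Lemma 2.3 with $d=la'$. Part (1) of that lemma now gives (3).\qed

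\medskip
Put $O=\Nat(M,D_j(V'))$ and $O_k=\Nat(B_k,D_j(V'))$. There is a cofibre sequence
\begin{equation}\label{block}
\Nat(S^{kV\oplus V'},D_j(V'))\longrightarrow\Nat(S^{kV},D_j(V'))\longrightarrow O_k.
\end{equation}
By Lemma 2.3(1), $O$ is built from the finitely many $O_k$ with $ka\leq la'$.

We first take $W_0=0$ and $V=V'=aU$. By Lemma 2.3(1) and (2), $H\wedge O\simeq\Nat(M,H\wedge D_j)$, which depends only on the $H$-module $H\wedge M$. So Lemma 2.4(2) gives a splitting of the filtration
\begin{equation}\label{split}
H_*O\cong\bigoplus_kH_*O_k,
\end{equation}
compatible with doubling. The splitting need not respect Steenrod operations, but it shows that $H^*O$ is an iterated extension of the $\cA$-modules $H^*O_k$.

For $1\leq k\leq l$ put $N_k=\Nat(S^{kV},D_j(V))$ and $L_k=L(ak,al)$. Then $O_l=N_l$, and for $k<l$ the spectrum $O_k$ is the cofibre of $N_{k+1}\to N_k$.

\begin{lemma}
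The following statements hold in negative degrees.
\begin{enumerate}
\item $H^*N_k$ has a filtration by $\cA$-submodules with quotients $x\otimes H^*D_j(0)$, where $x$ runs over the monomials in $H^*L_k$. The map $H^*N_k\to H^*N_{k+1}$ is injective, and its cokernel has such a filtration indexed by the remaining monomials of $H^*L_{k+1}$.
\item One doubling annihilates the kernel of $H_*N_k\to H_*D_j(0)$.
\end{enumerate}
\end{lemma}

\noindent{\em Proof:} By [AD] and Lemma 2.3(2), $N_k$ is the Steinberg summand of $\Sigma^{-j}(S^{-\rho}\wedge L_{k+})_{hE}$. By the Thom isomorphism, its negative degrees involve $H^*(L_k)_{hE}$ only in degrees at most $l+j-1\leq2l-2$. We work in that range.

The space $(L_k)_{hE}$ is the pullback of
$$
BE\longrightarrow BSp(al)\longleftarrow BSp(al-ak).
$$
The Stiefel--Whitney classes of $\rho$ are the Dickson invariants, which start in degree $l/2$. So $w_{4i}$ vanishes on $BE$ for $0<4i<2l$. It also vanishes on $BSp(i-1)$. The difference of two chosen nullhomotopies defines a class $\tilde x_i\in H^{4i-1}(L_k)_{hE}$ for $i>al-ak$, compatibly in $k$, which restricts to $x_i$ on the fibre. In our range, $H^*(L_k)_{hE}$ is therefore free over $H^*BE$ on the square-free monomials in the $\tilde x_i$, and it injects into $H^*(L_l)_{hE}$.

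The space $(L_l)_{hE}$ is a principal $Sp(al)$-bundle over $BE$, and the action takes $\tilde x_i$ to $\tilde x_i\otimes1+1\otimes x_i$. So the classes with trivial coaction are exactly those from $H^*BE$. It follows that, modulo $H^*BE$, the class $\tilde x_i$ is fixed by $GL_j(\mathbb F_2)$, its square is zero, and its Steenrod squares are given by the same formulas as those of $x_i$.

Order the monomials by increasing length and, within a given length, by decreasing degree. The resulting filtration is preserved by $\cA$ and by $GL_j(\mathbb F_2)$. Its quotients are shifted copies of $H^*BE$. Taking Thom modules and Steinberg summands proves (1).

The pullback of a class $\tilde x_i$ for the doubled representation has trivial coaction, because $2x_i=0$. So in cohomology the image of doubling lies in $H^*BE$. Dualizing proves (2).\qed

\begin{lemma}
A tower of height $j-1$ for $V=V'=aU$ extends to height $j$ after one doubling. If $j=1$ or $j=3$, no doubling is needed.
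\end{lemma}

\noindent{\em Proof:} By Lemmas 2.2 and 2.5, each $O_k$ is free, and hence so is $O$. The generators for $O_l$ have degrees $|x|-2j-1$, where $x$ is a monomial in the $x_i$. For $k<l$ the generators for $O_k$ have degrees $|x|-2j$ with $x\neq1$. No monomial has degree $1$, $4$ or $5$. Thus $\pi_{-2}O=0$ for $j=1$ and $j=3$.

In general, let $o\in\pi_{-2}O$, and let $(h_k)$ be its Hurewicz image under \eqref{split}. For $k<l$, the group $H_{-2}O_k$ injects into $H_{-3}N_{k+1}$, and its image maps to zero in $H_{-3}D_j(0)$. By Lemma 2.5(2), doubling kills $h_k$.

By Lemma 2.3(3), $O_k^\infty\simeq0$ for $k<l$, and so $O^\infty\simeq O_l^\infty\simeq D_j(0)$. Since $\pi_{-2}D_j(0)=0$, the class $h_l$ maps to zero in $H_{-2}D_j(0)$. So doubling kills $h_l$ as well. The doubled spectrum $O$ is again free, so the doubled class $o$ is zero.\qed

\begin{corollary}
For $b\geq2$ there is a tower of height $b+1$ for $V=V'=2^{b-1}U$.
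\end{corollary}

Further doubling of this tower would lose the dimension $2n=2^{b+1}$. So we fix that dimension and keep only part of the naturality there. Let $W$ range over the full subcategory of $\cJ$ on $0$ and $\HH$, and put $W_0=(n/2)W$. Write $V_0=\HH^{n/2}$ and $G=Sp(1)=\operatorname{Aut}(\HH)$. Then $G$ acts freely on $S(kV_0)$, and the quotient has one cell in each dimension $0,4,\ldots,2nk-4$. Call $\theta=a'/a$ the {\em ratio} of a pair $V\subseteq V'$.

\begin{lemma}
Suppose given a tower of height $j-1$ and ratio $\theta$, natural in $(W,U)$. Put $\theta'=\theta$ if $j$ is odd and $\theta'=\theta l/(l-1)$ if $j$ is even. Assume that
\begin{equation}\label{range}
2n(k-l)+2j-2\leq l\quad\text{for all integers }k\leq\theta'l.
\end{equation}
Then there is a tower of height $j$ and ratio $\theta'$ which, at $(W,U)=(\HH,0)$, extends the given one.
\end{lemma}

\noindent{\em Proof:} We pass to the colimit under doubling of $U$. A class which vanishes there vanishes after finitely many doublings.

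Let $R$ be the fibre of the map from $O^\infty$ to the corresponding spectrum for $W=0$ alone. It is the colimit under doubling of
$$
\Nat_U\bigl(M|_{W=\HH}\big/M|_{W=0},\ D_j(V_0\oplus a'U)\bigr)^{hG}.
$$
Define $R_k$ in the same way from $B_k$. The sources here are built from functors $(S^{kV_0}/S^0)\wedge S^{mU}$, and $S^{kV_0}/S^0=\Sigma S(kV_0)_+$ is a finite free $G$-complex. So these constructions commute with colimits in the target. In particular, the splitting \eqref{split} holds for $R$, compatibly with restriction and pullback.

The two spheres in \eqref{block} contain $ka+a'$ and $ka$ copies of $U$. Lemma 2.3 gives
$$
R_k\simeq\begin{cases}
\Map(S^{kV_0}\wedge S(V_0)_+,D_j(V_0))^{hG}&\text{if }k\leq\theta(l-1),\\
\Map(\Sigma S(kV_0)_+,D_j(V_0))^{hG}&\text{if }\theta(l-1)<k\leq\theta l,\\
0&\text{if }k>\theta l.
\end{cases}
$$
For $W=0$ alone the three answers are $0$, $D_j(0)$ and $0$, and $\pi_{-2}$ vanishes on all of them. Hence the obstruction lifts to a class $o\in\pi_{-2}R$.

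The free $G$-cells filter $R_k$ by desuspensions of $D_j(V_0)$. In the first case their bottom cells have the odd dimensions
$$
2n(l-k)-2j-1-4i,\qquad0\leq4i\leq2n-4.
$$
In the second case they have the dimensions
$$
2nl-2j-2-4i,\qquad0\leq4i\leq2nk-4.
$$
For the ratio $\theta'$, condition \eqref{range} shows that all these numbers are at least $-l$. In the first case one applies it to $k+1$. So Lemma 2.2 applies to every piece. We conclude that $\pi_{-2}R_k=0$ in the first case. If $j$ is odd, the dimensions in the second case are divisible by $4$. Then $\pi_{-2}R=0$ and we are done.

Let $j$ be even. Restrict along $U\mapsto lU$ and then pull back, so that $(a,a')$ becomes $((l-1)a,la')$. The new ratio is $\theta'$. Denote the new spectra by $R'$ and $R'_k$, and the image of $o$ by $o'$.

Each $R'_k$ is free. Indeed, each piece of its filtration is attached to pieces whose generators lie at least four degrees lower, so the connecting maps in cohomology vanish in negative degrees. By \eqref{split}, $R'$ is free too. It therefore suffices to show that the Hurewicz image $(h'_k)$ of $o'$ is zero.

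For $k>\theta l$, the class $h'_k$ comes from $H_{-2}R_k=0$. For $k\leq\theta l=\theta'(l-1)$, the spectrum $R'_k$ falls under the first case. So $\pi_{-2}$ vanishes on the quotient of $R'$ built from these $R'_k$. Since \eqref{split} splits the filtration, $h'_k=0$ for these $k$ as well. Thus $o'=0$.\qed

\medskip
\noindent{\em Proof of Theorem 1.1:} The case $n=2$ is classical, so let $n=2^b\geq4$. Restrict the tower of Corollary 2.7 along $(W,U)\mapsto W\oplus U$. This gives a tower of height $b+1$ and ratio $1$. We apply Lemma 2.8 for $j=b+2,b+3,\ldots$ in turn.

The ratio changes only for even $j$, and always $l\geq4n$. The sum of $1/l$ over these steps is at most $1/(3n)$. So every ratio that occurs satisfies
$$
\theta'\leq\Bigl(1-\frac1{3n}\Bigr)^{-1},\qquad2n(\theta'-1)\leq\frac{2n}{3n-1}\leq\frac8{11}.
$$
For $l\geq32$ we have $2j-2\leq3l/11$, which gives \eqref{range}. The only other case is $n=4$ and $l=16$. There $\theta'=16/15$ and $k\leq17$, so the left side of \eqref{range} is at most $14$.

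Evaluating at $(W,U)=(\HH,0)$ gives an infinite tower $\cdots\to X_1\to X_0$ over $J(S^{2n})\simeq\Omega S^{2n+1}$, with fibres $F_j(V_0)$. Let $T$ be its limit. By Lemma 2.1, the fibre of $T\to\Omega S^{2n+1}$ is $S^{2n-1}_{(2)}$. On fibres, $T\to X_0$ is the stabilization map of this sphere. The connecting map for $X_0$ is, up to sign, $\Omega e$, which has degree $\pm2$ on the bottom cell. Localizing at $2$ and choosing the orientation of the fibre gives the theorem.\qed

\medskip
\noindent{\em Proof of Theorem 1.2:} By Lemma 2.6 there is a tower of height $1$ for $V=V'=U$. Restrict it along $U\mapsto V_0\oplus U$, where $V_0=\HH^{n/2}$ is now constant, and pull it back to $J_K(S^V)$. Lemma 2.4(3) holds over this base with $M_K$ in place of $M$.

Let $j\geq2$. By \eqref{block} and Lemma 2.3, the spectrum $\Nat(M_K,D_j)^\infty$ is built from two kinds of pieces:
$$
\Sigma^{-2nk}D_j(V_0)\quad(k\leq l),\qquad\Sigma^{1-2n(k+1)}D_j(V_0)\quad(k\leq l-1),
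$$
where $1\leq k\leq K$. All bottom cells have dimension at least $-2j-1$, so Lemma 2.2 applies. For the first kind this dimension is odd. For the second kind it is $2nm-2j$, where $m=l-k-1$. It equals $-2$ only if $j=nm+1$. In that case $m\geq1$ and
$$
k=2^{nm+1}-m-1\geq2^{n+1}-2>K,
$$
which is excluded. So every obstruction vanishes after finitely many doublings of $U$. Evaluating at $U=0$ and passing to the limit, as in the proof of Theorem 1.1, gives the fibration.\qed

\end{document}
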